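\documentclass[10pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\rank}{rank}
\newcommand{\lang}{\mathcal B}
\newcommand{\alf}{\mathscr A}
\newcommand{\blf}{\mathscr T}
\newcommand{\con}{\mathscr C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Folner}{F{\o}lner }
\renewcommand{\phi}{\varphi}

\title[Equal Entropy Covers of Sofic Shifts]{Equal Entropy Covers of Sofic Shifts\\ over Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study covers of sofic shifts by shifts of finite type over a countable amenable group. We prove that all sofic shifts have covers of the same entropy if and only if every finitely generated subgroup is virtually cyclic. In particular, the question of B.~Weiss on equal entropy covers over $\Z^d$ has a negative answer for every $d\geq 2$. The counterexamples are strongly irreducible and are quasi-uniform limits of shifts of finite type. They have no equal entropy cover even when the local rules may consult an arbitrary subshift of zero entropy, such as a regular Toeplitz system. The proof compares the rank of a matrix of cylinder probabilities with the size of the boundary of a \Folner set.
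\end{abstract}

\maketitle

\section{Introduction}

The size of a subshift $X$ over a countable amenable group $G$ is measured by its \emph{topological entropy}
\[
h(X)=\lim_{n\to\infty}\frac{\log|\lang_{F_n}(X)|}{|F_n|},
\]
where $\{F_n\}_{n\in\N}$ is a \Folner sequence and $\lang_F(X)$ is the set of patterns of shape $F$ seen in $X$. Changing configurations on a set of small Banach density has little effect on this number. In other words, entropy is continuous in the Weyl pseudometric, as shown by Downarowicz and Iwanik \cite{DI} for $\Z$ and by {\L}\k{a}cka and Straszak \cite{LS} for amenable groups. Sparse changes thus control entropy up to a small error. Infinitely many of them, organized along a Toeplitz skeleton, can reach an exact value. This is how Krieger's theorem \cite{Krieger} on the entropies of Toeplitz configurations is recovered in \cite{LS}.

We consider a problem in which the passage from approximate to exact entropy is the whole difficulty. A subshift is \emph{sofic} if it is a factor of a shift of finite type, which is then called its \emph{cover}. Sofic shifts were introduced by Weiss \cite{Weiss}, and over $\Z$ each of them has a cover of the same entropy \cite{CP,LM}. Weiss asked whether this remains true over $\Z^d$ for $d\geq2$; the question is recorded in Boyle's list of open problems \cite{Boyle}. Desai \cite{Desai} constructed covers whose entropy exceeds that of the sofic shift by arbitrarily little. Bland, McGoff and Pavlov \cite{BMP} did the same over all countable amenable groups. In both constructions the excess is spent on the boundaries of large tiles, a set of small density. Moreover, Hochman and Meyerovitch \cite{HM} proved that sofic shifts and shifts of finite type over $\Z^d$ have the same set of entropies. We know of no earlier answer to the question for any $d\geq 2$.

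We answer it for every countable amenable group $G$. We prove that \emph{every sofic shift over $G$ has a cover of the same entropy if and only if every finitely generated subgroup of $G$ is virtually cyclic} (Theorem~\ref{thm:main}). Hence the answer is negative for $\Z^d$ with $d\geq2$.

The counterexample is the shift $Y$ whose points are the satisfiable systems of local Boolean constraints. It is strongly irreducible, and shifts of finite type approximate it from inside in the Weyl pseudometric. We also show that a skeleton does not help here. There is no equal entropy cover of $Y$ even if its local rules may consult an arbitrary subshift of zero entropy.

The proof uses measures of maximal entropy. On a shift of finite type such a measure is a Markov field. So a matrix of joint probabilities of events inside and outside a finite set $A$ has rank at most exponential in the size of the boundary of $A$. On $Y$ such a measure gives the same probability to all satisfiable patterns surrounded by empty constraints. This lets us find among these matrices one whose rank is exponential in $|A|$. For a \Folner set the two bounds are incompatible.

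The first ingredient goes back to Lanford and Ruelle \cite{LR} and was developed for subshifts in \cite{BS,Meyerovitch,GP}. The second is the rank method of communication complexity \cite{MS}, which was used in \cite{AGMR} to separate unambiguous from general recognizable picture languages. Bounds on the information crossing a boundary are also the usual way of proving that a subshift is not sofic \cite{KM,GJ}. What is new here is that equality of entropies forces a rank bound, and that this bound can be violated in every amenable group which is not locally virtually cyclic.

\section{Notation, Basic Definitions and Setting}

The letter $G$ stands for a countable amenable group with identity $e$, and $\Fin(G)$ for the family of its non-empty finite subsets. We fix a left \Folner sequence $\{F_n\}_{n\in\N}$, so that $|KF_n\setminus F_n|=o(|F_n|)$ for every $K\in\Fin(G)$. A group is \emph{virtually cyclic} if it has a cyclic subgroup of finite index. This includes finite groups.

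All alphabets are finite. The group acts on $\alf^G$ by $(hx)_g=x_{gh}$, and a \emph{subshift} is a non-empty closed invariant subset of $\alf^G$. A \emph{pattern} on a finite set $W$ is an element $u\in\alf^W$, and $[u]=\{x: x|_W=u\}$ is its cylinder. The pattern $u$ \emph{occurs in $x$ at $g$} if $gx\in[u]$. This is a condition on the coordinates of $x$ in $Wg$. We put $\lang_W(X)=\{x|_W:x\in X\}$. Patterns on disjoint sets are joined by juxtaposition.

A subshift $X$ is \emph{of finite type} if there are a \emph{window} $M\in\Fin(G)$ with $e\in M$ and a set $\mathcal L\subset\alf^M$ of \emph{allowed} patterns such that
\[
X=\{x\in\alf^G:(gx)|_M\in\mathcal L\text{ for every }g\in G\}.
\]
A continuous equivariant map $\pi$ between subshifts is given by a local rule, that is, $\pi(x)_g$ is a fixed function of finitely many coordinates of $gx$. If $\pi$ is onto, it is a \emph{factor map}. A subshift $X$ is \emph{strongly irreducible} if there is $K\in\Fin(G)$ such that any patterns $u\in\lang_V(X)$ and $u'\in\lang_{V'}(X)$ with $KV\cap V'=\emptyset$ satisfy $uu'\in\lang_{V\cup V'}(X)$.

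Let $T\subset\blf^G$ be any subshift. We say that a subshift $X\subset\alf^G\times\blf^G$ is \emph{of finite type over $T$} if
\[
X=X_0\cap(\alf^G\times T)
\]
for a shift of finite type $X_0$. If $T$ is a point, this is the usual notion. We will take $h(T)=0$. Examples of such $T$ are the orbit closures of regular Toeplitz configurations \cite{LS} and the zero entropy tiling systems of \cite{DHZ}.

For an invariant measure $\mu$ let $H_\mu(F)$ be the Shannon entropy of its marginal on $F$, and let $h(\mu)=\lim_n H_\mu(F_n)/|F_n|$. We call $\mu$ \emph{maximal} for $X$ if it is an ergodic measure on $X$ with $h(\mu)=h(X)$. We use the following standard facts (see \cite{KL}, and \cite{DFR} for the infimum rule).
\begin{itemize}[leftmargin=*]
\item One has $h(X\times X')=h(X)+h(X')$ and $h(X)=\inf_{F\in\Fin(G)}|F|^{-1}\log|\lang_F(X)|$.
\item Every invariant measure on $X$ satisfies $h(\mu)\leq h(X)$, and $X$ has a maximal measure.
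\item Factor maps increase neither topological nor measure entropy. Every ergodic measure on a factor is the image of an ergodic measure.
\item If $\mu$ is ergodic, then $|F_n|^{-1}\sum_{g\in F_n}1_{[u]}(gx)$ tends to $\mu[u]$ in $L^2(\mu)$.
\end{itemize}

The \emph{upper Banach density} of $B\subset G$ is $D^*(B)=\lim_n\sup_{g}|B\cap F_ng|/|F_n|$. On $\alf^G$ the Weyl pseudometric is uniformly equivalent to $D^*(x,x')=D^*(\{g:x_g\neq x'_g\})$, see \cite{LS}. Ranks of matrices are taken over $\mathbb R$.

\section{Maximal Measures and Replacement of Patterns}\label{sec:replace}

In this section $G$ is infinite. Let $X$ be a subshift and let $u,v$ be patterns on the same set $W$. We say that \emph{$v$ can replace $u$ in $X$} if for every $x\in X\cap[u]$ the configuration obtained from $x$ by writing $v$ on $W$ belongs to $X$. By invariance, the same is then true for occurrences of $u$ at any $g\in G$.

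Lemma~\ref{lem:replace} is a version of the inequality of Garc\'{\i}a-Ramos and Pavlov \cite{GP}. We include a counting proof, in the spirit of theirs, which works in every infinite amenable group.

\begin{lem}\label{lem:replace}
If $\mu$ is maximal for $X$ and $v$ can replace $u$ in $X$, then $\mu[u]\leq\mu[v]$.
\end{lem}

\begin{proof}
Suppose that $\mu[u]>\mu[v]$. Put $w=|W^{-1}W|$ and pick $\eps>0$ such that
\[
\Lambda:=\frac{\mu[u]-(w+1)\eps}{\mu[v]+(w+1)\eps}>1.
\]
Write $F=F_n$. For $p\in\alf^F$ let $N_u(p)$ be the number of $g\in F$ such that $Wg\subset F$ and $u$ occurs in $p$ at $g$. Define $N_v(p)$ in the same way, and let
\[
\mathcal G_n=\big\{p\in\lang_F(X): N_u(p)\geq(\mu[u]-\eps)|F|\text{ and }N_v(p)\leq(\mu[v]+\eps)|F|\big\}.
\]
All but $o(|F|)$ elements $g\in F$ satisfy $Wg\subset F$. So by the mean ergodic theorem the probability that $x|_F\in\mathcal G_n$ tends to $1$. Therefore $H_\mu(F)\leq\log|\mathcal G_n|+o(|F|)$, and since $\mu$ is maximal we get
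\begin{equation}\label{eq:typical}
\liminf_{n\to\infty}\frac{\log|\mathcal G_n|}{|F_n|}\geq h(X).
\end{equation}

Let $k=\lfloor\eps|F|\rfloor$. We count the tuples $(p,g_1,\ldots,g_k)$ in which $p\in\mathcal G_n$ and $g_1,\ldots,g_k$ are occurrences counted by $N_u(p)$ with pairwise disjoint sets $Wg_i$. A translate $Wg_i$ meets $Wg$ for at most $w$ elements $g$. Hence the number of tuples is at least
\[
|\mathcal G_n|\cdot\big((\mu[u]-(w+1)\eps)|F|\big)^k.
\]
Given a tuple, replace $u$ by $v$ at $g_1,\ldots,g_k$, one after another. We obtain $p'\in\lang_F(X)$ with
\[
N_v(p')\leq N_v(p)+wk\leq(\mu[v]+(w+1)\eps)|F|.
\]
The tuple can be recovered from $(p',g_1,\ldots,g_k)$, and each $g_i$ is counted by $N_v(p')$. So the number of tuples is at most
\[
|\lang_F(X)|\cdot\big((\mu[v]+(w+1)\eps)|F|\big)^k.
\]
Thus $|\lang_F(X)|\geq|\mathcal G_n|\Lambda^k$. By \eqref{eq:typical} this gives $h(X)\geq h(X)+\eps\log\Lambda$, a contradiction.
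\end{proof}

As a consequence we get the Markov property in the form that we need.

\begin{lem}\label{lem:markov}
Let $X=X_0\cap(\alf^G\times T)$, where $X_0$ is of finite type with window $M$, and let $\mu$ be maximal for $X$. Fix $A\in\Fin(G)$, put $E=MM^{-1}A$, and fix a finite set $W\supset E$ and $\beta\in\blf^W$. Then for every $\kappa\in\alf^{E\setminus A}$ there are real functions $\chi_\kappa$ on $\alf^A$ and $\psi_\kappa$ on $\alf^{W\setminus E}$ such that
\[
\mu\big([\alpha\kappa\gamma]\times[\beta]\big)=\chi_\kappa(\alpha)\,\psi_\kappa(\gamma)
\quad\text{for all }\alpha\in\alf^A\text{ and }\gamma\in\alf^{W\setminus E}.
\]
\end{lem}

\begin{proof}
Every translate $Mg$ which meets $A$ is contained in $E$. Put $\chi_\kappa(\alpha)=1$ if the pair $(\alpha\kappa,\beta)$ shows an allowed pattern on each of these translates, and $\chi_\kappa(\alpha)=0$ otherwise. In the second case the cylinder misses $X$.

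If $\chi_\kappa(\alpha)=\chi_\kappa(\alpha')=1$, then $(\alpha'\kappa\gamma,\beta)$ can replace $(\alpha\kappa\gamma,\beta)$ in $X$. Indeed, the replacement changes neither the point of $T$ nor the patterns on translates of $M$ which miss $A$. The roles of $\alpha$ and $\alpha'$ are symmetric, so by Lemma~\ref{lem:replace} both cylinders have the same measure. Let $\psi_\kappa(\gamma)$ be this common value, or $0$ if $\chi_\kappa$ vanishes identically.
\end{proof}

\section{The Shift of Satisfiable Constraints}\label{sec:shift}

\subsection{Definition and Basic Properties}
We keep assuming that $G$ is infinite. Fix a symmetric set $S\in\Fin(G)$ containing $e$; it will be chosen in Section~\ref{sec:rows}. Let $\Omega=\{0,1\}^4$. An \emph{assignment} is an element $\omega\in\Omega^G$, so it places four bits at every site. A \emph{constraint} is a subset of $\Omega^S$, and $\con$ is the alphabet of all constraints. The constraint $\top=\Omega^S$ imposes no condition.

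An assignment $\omega$ \emph{satisfies} $y\in\con^G$ if $(g\omega)|_S\in y_g$ for every $g\in G$. Thus the symbol $y_g$ is an arbitrary condition on the bits at the sites in $Sg$. Define
\[
Y=\{y\in\con^G:\text{some assignment satisfies }y\}.
\]
The pairs $(y,\omega)$ such that $\omega$ satisfies $y$ form a shift of finite type. Hence $Y$ is sofic. Changing any symbols of a point of $Y$ to $\top$ gives again a point of $Y$.

\begin{lem}\label{lem:moat}
Let $V,W\in\Fin(G)$ with $S^2V\subset W$, and let $y\in\con^G$ be equal to $\top$ outside $V$. If $y\in Y$, then $y|_W$ can replace every pattern on $W$ in $Y$. If $y\notin Y$, then $y|_W\notin\lang_W(Y)$.
\end{lem}

\begin{proof}
Suppose that $\omega$ satisfies $y$ and $\omega'$ satisfies some $y'\in Y$. Take the assignment equal to $\omega$ on $SV$ and to $\omega'$ elsewhere. It meets the constraint $y_g$ for $g\in V$, and trivially for $g\in W\setminus V$. For $g\notin W$ we have $Sg\cap SV=\emptyset$, so it meets the constraint $y'_g$. This proves the first claim. For the second, note that an assignment which satisfies a configuration agreeing with $y$ on $V$ also satisfies $y$.
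\end{proof}

Taking $W=S^2V$ we see that $Y$ is strongly irreducible, with $K=S^2$. Furthermore, a maximal measure can only detect whether $y$ is satisfiable.

\begin{cor}\label{cor:uniform}
Let $T$ be a subshift and let $\lambda$ be maximal for $Y\times T$. Let $V,W\in\Fin(G)$ with $S^2V\subset W$, and let $\beta\in\blf^W$ satisfy $\lambda(Y\times[\beta])>0$. Then there is $p>0$ such that every $y\in\con^G$ equal to $\top$ outside $V$ satisfies
\[
\lambda\big([y|_W]\times[\beta]\big)=p\cdot 1_Y(y).
\]
\end{cor}

\begin{proof}
Let $p=\max\{\lambda([u]\times[\beta]):u\in\con^W\}$, which is positive. If $y\in Y$, then by Lemma~\ref{lem:moat} the pattern $(y|_W,\beta)$ can replace every $(u,\beta)$ in $Y\times T$. By Lemma~\ref{lem:replace} its measure equals $p$. If $y\notin Y$, its measure is zero.
\end{proof}

\subsection{Approximation in the Weyl Pseudometric}
The next proposition is not needed for the main theorem. Together with that theorem it shows that having an equal entropy cover, unlike the value of entropy, is not stable under quasi-uniform limits.

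\begin{prop}\label{prop:weyl}
For every $\eps>0$ there is a shift of finite type $Y'\subset Y$ such that each $y\in Y$ satisfies $D^*(y,y')\leq\eps$ for some $y'\in Y'$.
\end{prop}

\begin{proof}
Join two sites $g,g'$ carrying symbols other than $\top$ if $g'\in S^2g$, and call the connected components \emph{clusters}. For distinct clusters $V,V'$ the sets $SV$ and $SV'$ are disjoint. So a configuration is satisfiable if and only if the constraints in each cluster are. It follows that the set $Y_k$ of points of $Y$ whose clusters have at most $k$ elements is of finite type.

By the tiling theorem of \cite{DHZ}, $G$ can be partitioned into right translates of finitely many sets $F\in\Fin(G)$ with $|S^2F\setminus F|\leq\eps|F|/|S^2|$. Let $k$ be the largest size of a tile. Let $B$ consist of those $g$ for which $S^2g$ is not contained in the tile of $g$. Then $B$ occupies a proportion at most $\eps$ of every tile, so $D^*(B)\leq\eps$. Writing $\top$ on $B$ turns any point of $Y$ into a point of $Y_k$.
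\end{proof}

\section{Rows and Columns in a Group}\label{sec:rows}

In this section and in Section~\ref{sec:negative} we assume that $G$ has a finitely generated subgroup $H$ which is not virtually cyclic. Our goal is Proposition~\ref{prop:rank}, which provides matrices of large rank.

For a finite symmetric generating set $S\ni e$ of $H$, we make $G$ into a graph with the edges $\{g,sg\}$, where $s\in S\setminus\{e\}$. Its components are the cosets $Hg$, and right translations are automorphisms.

\subsection{Two Partitions}
In $\Z^2$ a site is determined by its row and its column. We need a substitute for this in $H$. A reader interested only in $\Z^d$ may take $H=\Z^2$ with the standard generators and $\theta=1$, and skip the next proof.

\begin{lem}\label{lem:partitions}
There are a finite symmetric generating set $S\ni e$ of $H$ and $\theta>0$ with the following property. For every $B\in\Fin(H)$ there are two partitions $\mathcal R$ and $\mathcal C$ of $H$ into infinite connected sets such that $B$ meets at least $\theta|B|$ atoms of $\mathcal R\vee\mathcal C$.
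\end{lem}

\begin{proof}
Assume first that $H$ is virtually nilpotent. Let $N$ be a torsion-free nilpotent subgroup of finite index, and let $s_1\neq e$ be central in $N$. The group $N/\langle s_1\rangle$ is finitely generated, nilpotent and infinite, so some $s_2\in N$ has infinite order in it. Choose $S$ containing $s_1$ and $s_2$. The partitions into the cosets $\langle s_1\rangle g$ and into the cosets $\langle s_2\rangle g$ work with $\theta=1$.

Now assume that $H$ is not virtually nilpotent, and take any $S$. Let $p_n(g,g')$ be the transition probabilities of the simple random walk on $H$. By the theorems of Gromov and Varopoulos, $p_n(e,e)$ decays faster than every power of $n$ (see \cite{Gromov} and \cite[Chapter VI]{VSC}). In particular, the walk is transient and
\[
L:=\sum_{n\geq0}(n+1)^3p_n(e,e)<\infty.
\]

We use Wilson's method rooted at infinity. Enumerate $H$ and start with the empty forest. From each vertex in turn run an independent random walk, stop it if it hits the current forest, and add its loop erasure to the forest. The law of the resulting spanning forest does not depend on the enumeration \cite[Theorem 5.1]{BLPS}. By construction all its trees are infinite, and two trees never merge.

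Let $q(g,g')$ be the probability that $g$ and $g'$ lie in the same tree. Beginning the enumeration with $g$ and $g'$, we see that $q(g,g')$ is at most the probability that the paths of independent walks from $g$ and $g'$ intersect. Hence
\[
q(g,g')\leq\sum_{i,j\geq0}\sum_{f\in H}p_i(g,f)p_j(g',f)=\sum_{n\geq0}(n+1)p_n(g,g').
\]

Let $\mathcal R$ and $\mathcal C$ be the partitions into the trees of two independent copies of the forest. Let $a(g)$ be the size of the atom of $\mathcal R\vee\mathcal C$ containing $g$. Then
\[
\mathbb E\,a(g)=\sum_{g'\in H}q(g,g')^2\leq\sum_{n,n'\geq0}(n+1)(n'+1)p_{n+n'}(g,g)\leq L.
\]
The number of atoms meeting $B$ is at least $\sum_{g\in B}1/a(g)$. By Jensen's inequality its expectation is at least $|B|/L$. So some realization works with $\theta=1/L$.
\end{proof}

From now on $S$ and $\theta$ are as in Lemma~\ref{lem:partitions}, and $Y$ is the sofic shift defined in Section~\ref{sec:shift} for this $S$.

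\begin{lem}\label{lem:ends}
If $R,C\subset H$ are infinite and $E\subset H$ is finite, then some path in $H\setminus E$ joins a point of $R$ to a point of $C$.
\end{lem}

\begin{proof}
An infinite finitely generated group has one, two or infinitely many ends. A group with two ends is virtually cyclic. A group with infinitely many ends contains a non-abelian free group, by Stallings' theorem \cite{Stallings}. So the amenable group $H$ has one end. Since the graph is locally finite, $H\setminus E$ has a component with finite complement. This component meets both $R$ and $C$.
\end{proof}

\subsection{Testing Whether Two Sets Intersect}
We now build a finite system of constraints which compares a set written inside a given region with a set written far from it.

\begin{lem}\label{lem:circuit}
Let $B\subset E$ belong to $\Fin(H)$. There are an integer $m\geq\theta|B|$, a set $V\in\Fin(H)$ and configurations $y^{I,J}\in\con^G$, indexed by $I,J\subset\{1,\ldots,m\}$ and equal to $\top$ outside $V$, such that:
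\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item the symbol $y^{I,J}_g$ depends only on $I$ if $g\in B$, only on $J$ if $g\notin E$, and on neither if $g\in E\setminus B$;
\item $y^{I,J}\in Y$ if and only if $I\cap J\neq\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:partitions} there are $m\geq\theta|B|$ sites $g_1,\ldots,g_m\in B$ lying in distinct atoms of $\mathcal R\vee\mathcal C$. Let $R_i\in\mathcal R$ and $C_i\in\mathcal C$ be the sets containing $g_i$. The pairs $(R_i,C_i)$ are distinct.

Applying Lemma~\ref{lem:ends} repeatedly, choose pairwise disjoint finite paths $P_1,\ldots,P_m$ in $H\setminus E$ such that $P_i$ joins a point $a_i\in R_i$ to a point $b_i\in C_i$. For each $R$ among $R_1,\ldots,R_m$ choose a finite connected set $R'\subset R$ containing $g_i$ and $a_i$ for all $i$ with $R_i=R$. In the same way choose finite connected sets $C'\subset C$ containing $g_i$ and $b_i$ for all $i$ with $C_i=C$. Finally, choose a finite subtree $Q$ of $H$ containing $a_1,\ldots,a_m$, and fix a root $o\in Q$. Apart from the disjointness just stated, these sets may cross each other freely, because they will use different bits.

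Write the four bits of an assignment at $g$ as $(\mathsf r_g,\mathsf c_g,\mathsf p_g,\mathsf q_g)$. Given $I$ and $J$, consider the following conditions.
\begin{enumerate}[leftmargin=*]
\item The bit $\mathsf r$ agrees at adjacent sites of each $R'$. The same holds for $\mathsf c$ on each $C'$ and for $\mathsf p$ on each $P_i$.
\item For every $i$ one has $\mathsf p_{a_i}\leq\mathsf r_{a_i}$ and $\mathsf p_{b_i}\leq\mathsf c_{b_i}$.
\item One has $\mathsf q_o=1$. If $g\in Q$ and $\mathsf q_g=1$, then either $\mathsf q_{g'}=1$ for some child $g'$ of $g$, or $g\in\{a_1,\ldots,a_m\}$ and $\mathsf p_g=1$.
\item For every $i\notin I$ one has $\mathsf r_{g_i}\mathsf c_{g_i}=0$.
\item For every $i\notin J$ one has $\mathsf p_{a_i}=0$.
\end{enumerate}
Each individual condition involves only the bits in $Sg$ for some site $g$, and we attach it to such a site. We attach those in (4) to the sites $g_i\in B$, those in (5) to the sites $a_i\notin E$, and the others independently of $I$ and $J$. Let $y^{I,J}_g$ be the conjunction of the conditions attached to $g$. Only finitely many sites are used, and (a) holds.

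Suppose that an assignment satisfies $y^{I,J}$. Descending from the root according to (3), we reach some $a_i$ with $\mathsf p_{a_i}=1$. By (5) we have $i\in J$. By (1) and (2) the bit $\mathsf r$ equals $1$ on $R_i'$ and the bit $\mathsf c$ equals $1$ on $C_i'$. So $i\in I$ by (4).

Conversely, let $i\in I\cap J$. Let $\mathsf r$, $\mathsf c$ and $\mathsf p$ be the indicator functions of $R_i'$, $C_i'$ and $P_i$, and let $\mathsf q$ be that of the path in $Q$ from $o$ to $a_i$. Conditions (1), (2) and (5) hold because the sets $R'$ are pairwise disjoint, as are the sets $C'$ and the paths $P_j$. Condition (3) is clear. If $\mathsf r_{g_j}\mathsf c_{g_j}=1$, then $(R_j,C_j)=(R_i,C_i)$, so $j=i\in I$. Hence (4) holds as well, and (b) is proved.
\end{proof}

\begin{prop}\label{prop:rank}
Let $A\subset E$ belong to $\Fin(G)$. There are finite sets $\mathcal I$ and $\mathcal J$, a set $V\in\Fin(G)$ and configurations $y^{I,J}\in\con^G$, indexed by $(I,J)\in\mathcal I\times\mathcal J$ and equal to $\top$ outside $V$, such that:
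\begin{enumerate}[leftmargin=*,label=\textup{(\alph*)}]
\item the symbol $y^{I,J}_g$ depends only on $I$ if $g\in A$, only on $J$ if $g\notin E$, and on neither if $g\in E\setminus A$;
\item the matrix $D(I,J)=1_Y(y^{I,J})$ satisfies $\log_2\rank D\geq\theta|A|-|SA\setminus A|$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Hf_1,\ldots,Hf_k$ be the distinct cosets meeting $A$. Each of them is infinite and connected, so it contains a point of $SA\setminus A$. Hence $k\leq|SA\setminus A|$.

Identify $Hf_l$ with $H$ by the right translation and apply Lemma~\ref{lem:circuit} to $A\cap Hf_l$ and $E\cap Hf_l$. This gives an integer $m_l\geq\theta|A\cap Hf_l|$ and a family of configurations supported in $Hf_l$. Let $\mathcal I=\mathcal J$ consist of the tuples $(I_1,\ldots,I_k)$ with $I_l\subset\{1,\ldots,m_l\}$. Define $y^{I,J}$ by using the configuration indexed by $(I_l,J_l)$ on $Hf_l$, and $\top$ on the remaining cosets. Then (a) holds.

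Constraints in distinct cosets involve distinct bits. Therefore $D$ is the Kronecker product $D_{m_1}\otimes\cdots\otimes D_{m_k}$, where $D_m$ is the matrix indexed by pairs of subsets of $\{1,\ldots,m\}$ whose entry is $1$ if they intersect and $0$ otherwise. Subtracting $D_m$ from the all-ones matrix gives
\[
\begin{pmatrix}1&1\\1&0\end{pmatrix}^{\otimes m},
\]
which is invertible. So $\rank D_m\geq2^m-1\geq2^{m-1}$ for $m\geq 1$. We conclude that
\[
\log_2\rank D\geq\sum_{l=1}^k(m_l-1)\geq\theta|A|-|SA\setminus A|.\qedhere
\]
\end{proof}

\section{Equal Entropy Covers}

\subsection{Covers of the Shift $Y$}\label{sec:negative}
We now compare Lemma~\ref{lem:markov} with Proposition~\ref{prop:rank}.

\begin{thm}\label{thm:measure}
Let $X$ be of finite type over a subshift $T$ with $h(T)=0$, and let $\pi\colon X\to Y$ be continuous and equivariant. If $\mu$ is maximal for $X$, then $h(\pi\mu)<h(Y)$.
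\end{thm}

\begin{proof}
Write $X=X_0\cap(\alf^G\times T)$. We may record the symbol $\pi(x,t)_g$ as an additional component of $x_g$. Since $\pi$ is given by a local rule, this yields a conjugate subshift which is again of finite type over $T$. So we assume that $\pi(x,t)_g=\pi_0(x_g)$ for a map $\pi_0\colon\alf\to\con$, which we also apply to patterns. Let $M$ be a window of $X_0$.

Suppose that $h(\pi\mu)=h(Y)$. Let $\lambda$ be the image of $\mu$ under $(x,t)\mapsto(\pi(x,t),t)$. It is an ergodic measure on $Y\times T$, and
\[
h(\lambda)\geq h(\pi\mu)=h(Y)=h(Y\times T).
\]
Thus $\lambda$ is maximal for $Y\times T$.

Fix $A\in\Fin(G)$ and put $E=MM^{-1}A$. Take $V$, $y^{I,J}$ and $D$ from Proposition~\ref{prop:rank}. Put $W=E\cup S^2V$ and choose $\beta\in\blf^W$ with $\lambda(Y\times[\beta])>0$. Consider the matrix
\[
P(I,J)=\lambda\big([y^{I,J}|_W]\times[\beta]\big).
\]
By Corollary~\ref{cor:uniform} we have $P=pD$ with $p>0$. Hence
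\begin{equation}\label{eq:lower}
\log_2\rank P\geq\theta|A|-|SA\setminus A|.
\end{equation}

On the other hand, by Proposition~\ref{prop:rank}(a) we can write $y^{I,J}|_W=u_I\,u\,u'_J$, where $u_I$, $u$ and $u'_J$ are patterns on $A$, $E\setminus A$ and $W\setminus E$, respectively. Lemma~\ref{lem:markov} gives
\[
P(I,J)=\sum_{\pi_0(\kappa)=u}\Big(\sum_{\pi_0(\alpha)=u_I}\chi_\kappa(\alpha)\Big)\Big(\sum_{\pi_0(\gamma)=u'_J}\psi_\kappa(\gamma)\Big).
\]
For each $\kappa\in\alf^{E\setminus A}$ the summand is a function of $I$ times a function of $J$. Therefore
\begin{equation}\label{eq:upper}
\log_2\rank P\leq|MM^{-1}A\setminus A|\cdot\log_2|\alf|.
\end{equation}
Combining \eqref{eq:lower} and \eqref{eq:upper} for $A=F_n$, we get $\theta|F_n|=o(|F_n|)$, a contradiction.
\end{proof}

\begin{cor}\label{cor:cover}
Let $Z$ be any subshift, possibly a single point. If $X$ is of finite type over a subshift of zero entropy and $Y\times Z$ is a factor of $X$, then $h(X)>h(Y\times Z)$.
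\end{cor}

\begin{proof}
Suppose that the entropies are equal. Let $\nu$ be maximal for $Y\times Z$, and lift it to an ergodic measure $\mu$ on $X$. Then $h(\mu)\geq h(\nu)=h(X)$, so $\mu$ is maximal for $X$. The marginals of $\nu$ satisfy
\[
h(Y)+h(Z)=h(\nu)\leq h(\nu_Y)+h(\nu_Z),
\]
whence $h(\nu_Y)=h(Y)$. As $\nu_Y$ is the image of $\mu$ under a continuous equivariant map, this contradicts Theorem~\ref{thm:measure}.
\end{proof}

\begin{rem}
Call a measure on $\alf^G$ a \emph{Markov field} if there is $K\in\Fin(G)$ with $e\in K$ such that, for every $A\in\Fin(G)$, the coordinates in $A$ and those outside $KA$ are conditionally independent given those in $KA\setminus A$. Such a measure has the factorization of Lemma~\ref{lem:markov}, with $E=KA$ and with $T$ a point. So the proof of Theorem~\ref{thm:measure} also shows that no maximal measure of $Y$ is the image of a Markov field under a coordinatewise map.
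\end{rem}

\subsection{Locally Virtually Cyclic Groups}
The remaining groups are handled by reduction to the classical case of $\Z$.

\begin{lem}\label{lem:vc}
If $H$ is virtually cyclic, then every sofic shift $Z$ over $H$ has a cover of the same entropy.
\end{lem}

\begin{proof}
Over a finite group every subshift is of finite type. Otherwise let $N=\langle a\rangle$ be an infinite cyclic subgroup of finite index $k$, and let $R$ be a set of representatives of the cosets $rN$.

The map $z\mapsto((z_{ra^n})_{r\in R})_{n\in\Z}$ conjugates the action of $a$ to the shift $\sigma$ over $\Z$, and it takes shifts of finite type to shifts of finite type. So $Z$ with the action of $a$ is a sofic shift over $\Z$. A right-resolving presentation \cite[Chapter 3]{LM} gives a shift of finite type $\Sigma\subset\mathscr D^{\Z}$ and a continuous surjection $\phi\colon\Sigma\to Z$ with $\phi\circ\sigma=a\circ\phi$ whose fibres have bounded cardinality.

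For $x\in\mathscr D^H$ put $\rho(x)=(x_{a^n})_{n\in\Z}$, so that $\rho(ax)=\sigma\rho(x)$. Write $\pi=\phi\circ\rho$ where it is defined. Let $X$ consist of those $x\in\mathscr D^H$ which satisfy
\[
\rho(hx)\in\Sigma\quad\text{and}\quad\pi(hx)_r=\pi(rhx)_e\qquad\text{for all }h\in H\text{ and }r\in R.
\]
Since $\Sigma$ is of finite type and $\phi$ is given by a local rule, $X$ is of finite type. For $x\in X$ and $g=ra^n$ we have
\[
\pi(x)_g=\pi(a^nx)_r=\pi(gx)_e.
\]
Hence $\pi\colon X\to Z$ is $H$-equivariant.

Let $h_1,\ldots,h_k$ represent the cosets $Nh$. A configuration $x$ is the same thing as the $k$ sequences $\rho(h_jx)$. If $x\in X$ and $\pi(x)=z$, then $\rho(h_jx)\in\phi^{-1}(h_jz)$ for every $j$. Conversely, any such choice of sequences gives a configuration $x$ with $\pi(gx)=gz$ for all $g\in H$, and therefore $x\in X$. Thus $\pi$ is onto and has fibres of bounded cardinality.

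A factor map with finite fibres preserves the entropy of the homeomorphism $a$. On any subshift over $H$ the entropy of $a$ is $k$ times the entropy of the action of $H$. So $h(X)=h(Z)$.
\end{proof}

\begin{prop}\label{prop:positive}
If every finitely generated subgroup of $G$ is virtually cyclic, then every sofic shift $Z$ over $G$ has a cover of the same entropy.
\end{prop}

\begin{proof}
For a subshift $X$ over a subgroup $H$, let $\widetilde X$ be the set of configurations $x$ over $G$ with $(gx)|_H\in X$ for all $g\in G$. This operation preserves finite type and factor maps. For $F\in\Fin(G)$, the number $|\lang_F(\widetilde X)|$ is the product of the numbers $|\lang_{Fg^{-1}\cap H}(X)|$ over the cosets $Hg$ meeting $F$. So $h(\widetilde X)=h(X)$ by the infimum rule.

Take any cover of $Z$. Let $H$ be a finitely generated subgroup containing its window and the window of the local rule of the factor map. The cover imposes no relation between distinct cosets $Hg$, and the factor map acts on each coset separately. Hence $Z=\widetilde{Z_H}$ for a sofic shift $Z_H$ over $H$. By Lemma~\ref{lem:vc} there is a cover $X$ of $Z_H$ with $h(X)=h(Z_H)$. Then $\widetilde X$ is a cover of $Z$ of the same entropy.
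\end{proof}

\subsection{The Answer to the Question of Weiss}
We collect the above results in one statement.

\begin{thm}\label{thm:main}
For a countable amenable group $G$ the following conditions are equivalent:
\begin{enumerate}[leftmargin=*]
\item Every finitely generated subgroup of $G$ is virtually cyclic.
\item Every sofic shift over $G$ is a factor of a shift of finite type of the same entropy.
\item Every strongly irreducible sofic shift over $G$ is a factor of a subshift of the same entropy which is of finite type over a subshift of zero entropy.
\end{enumerate}
In particular, for every $d\geq2$ there is a strongly irreducible sofic shift over $\Z^d$ all of whose covers have strictly larger entropy.
\end{thm}

\begin{proof}
Proposition~\ref{prop:positive} gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is obvious. If (1) fails, then the shift $Y$ fixed in Section~\ref{sec:rows} is sofic and strongly irreducible. By Corollary~\ref{cor:cover} it violates (3).
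\end{proof}

\begin{rem}
The shift $Y$ has positive entropy, and the proof depends on this through Corollary~\ref{cor:uniform}. We do not know whether every sofic shift of zero entropy over $\Z^d$ has a cover of zero entropy.
\end{rem}

\end{document}
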